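\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dv}{div}
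\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[Fluctuations for strongly interacting diffusions]{A non-equilibrium Central Limit Theorem for strongly interacting diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider about $n$ Brownian particles on the $d$-dimensional torus, interacting through a non-negative pair potential whose range is the typical distance $n^{-1/d}$ between neighbours, and possibly through a mean-field force. Their empirical measure converges to the solution of a non-linear diffusion equation driven by the thermodynamic pressure. The fluctuations around this limit were identified by Spohn in equilibrium. We identify them out of equilibrium: in dimensions $d\le3$ they converge, as a process, to the Gaussian field predicted by fluctuating hydrodynamics. The result holds in the whole regime of strong spatial mixing, which for $d=1$ includes every density and temperature. In every dimension we show that, up to a factor $n^{o(1)}$, the relative entropy with respect to local equilibrium remains at most $\max(1,n^{1-2/d})$.

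The main step is a quantitative Boltzmann--Gibbs principle for continuum Gibbs measures. It combines a birth-and-death representation of the virial with the transport of one extra particle inside the cubes of a random dyadic partition.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For weakly interacting diffusions, the empirical measure is well understood at the level of both the law of large numbers and the central limit theorem, see \cite{FM,WZZ}. Bechtold and Coppini \cite{BC} proposed to study it through the mild form of the stochastic equation it satisfies for each fixed $n$, in a negative Sobolev space. They obtain a law of large numbers without independence of the initial positions. They leave open a bound of order $n^{-1/2}$ on the noise, uniform over time and test functions, and the description of the fluctuations.

These two questions, the rate $n^{-1/2}$ and the fluctuations, are much harder when the interaction is strong. In a suspension, a particle feels a few neighbours, each with an energy comparable to the temperature. Correlations then survive in the limit, and the equation for the empirical measure does not close. A law of large numbers has been known since the work of Varadhan \cite{Var}. The fluctuations are predicted to solve a linear stochastic equation of Dean--Kawasaki type \cite[Part II]{SpohnBook}, \cite{Saha}. To our knowledge this has been proved only in equilibrium \cite{Spohn}, even in dimension one.

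We prove this prediction out of equilibrium in dimensions one, two and three, together with the rate $n^{-1/2}$ in the law of large numbers. As in \cite{BC}, the starting point is a mild formulation for fixed $n$. The term to be controlled is now the difference between the microscopic virial and the linearized pressure. At a fixed time this term is as large as the fluctuations themselves. We show that its time integral is smaller by a power of $n$.

\subsection{Organization}
The remainder of this section introduces the model, recalls what is known and fixes the notation. Section 2 defines the limit equation and states the results; it also contains a discussion, a comparison with earlier work and an outline of the argument. The proofs are in Section 3. Appendix A gives the representation and concentration estimates for Gibbs measures, and Appendix B the estimates on local equilibrium.

\subsection{The model and known results}
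Let $\T^d=\R^d/\Z^d$. We fix a function $\Gamma\in C^\infty(\T^d\times\T^d,\R^d)$, possibly zero, and a radial potential $V$ such that
\begin{equation}\label{h:V}
V\in C^2(\R^d),\qquad V\ge0,\qquad V(0)>0,\qquad V(y)=0\ \text{ for }|y|\ge1 .
\end{equation}
The inverse temperature is included in $V$. For $n\in\mathbb N$ set $L=n^{1/d}$. Given independent Brownian motions $(B^i)$, consider on $\T^d$ the system
\begin{equation}\label{eq:sys}
\mathrm dx^i_t=-L\sum_{j\ne i}\nabla V\big(L(x^i_t-x^j_t)\big)\dd t+(\Gamma*\nu^n_t)(x^i_t)\dd t+\sqrt2\dd B^i_t,\qquad 1\le i\le N,
\end{equation}
where $(\Gamma*\nu)(x)=\int\Gamma(x,x')\,\nu(\mathrm dx')$ and
\[
\nu^n_t=\frac1n\sum_{i=1}^N\delta_{x^i_t}.
\]
The initial configuration is independent of the Brownian motions. The number $N$ of particles may be random, and we assume that $N\le Kn$ for a constant $K$.

The limit is expressed through Gibbs measures. A configuration is a finite point measure $\omega=\sum_i\delta_{y_i}$, and its energy is $U=\sum_{i<j}V(y_i-y_j)$. An \emph{activity} is a bounded measurable function $z\ge0$, defined either on $\R^d$ with compact support or on $\T_L=\R^d/L\Z^d$. The Gibbs measure $\psi_z$ is the probability on configurations whose $N$-particle part is
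\[
\frac1{\Xi_z\,N!}\,z(y_1)\cdots z(y_N)\,e^{-U}\dd y_1\cdots\mathrm dy_N ,
\]
where $\Xi_z$ is the normalizing constant.

\begin{definition}[Strong spatial mixing]
Let $z_*$ be the supremum of those $\bar z$ for which there are $C,a>0$ such that, for all activities $z,z'\le\bar z$ on $\R^d$ and all bounded Borel sets $\Lambda$,
\begin{equation}\label{d:ssm}
\norm{\psi_z-\psi_{z'}}_\Lambda\le C(1+\diam\Lambda)^d\,e^{-a\dist(\Lambda,\{z\ne z'\})} .
\end{equation}
The left side is the total variation distance between the laws of the configurations in $\Lambda$.
\end{definition}

For $\lambda<\log z_*$, let $\varrho(\lambda)$ and $\varrho_2(\lambda,\zeta)$ be the density and the pair correlation function at separation $\zeta$ of the infinite-volume Gibbs measure with constant activity $e^\lambda$. The pressure is
\begin{equation}\label{d:p}
p(\lambda)=\varrho(\lambda)-\frac1{2d}\int\zeta\cdot\nabla V(\zeta)\,\varrho_2(\lambda,\zeta)\dd\zeta .
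\end{equation}
The functions $\varrho$ and $p$ are smooth, with $p'=\varrho$ and $\varrho'>0$, see Lemma \ref{lem:thermo}. Thus $\varrho$ maps $(-\infty,\log z_*)$ onto an interval $(0,\rho_*)$, on which $P=p\circ\varrho^{-1}$ is smooth and satisfies $P'(\varrho)=\varrho/\varrho'>0$.

\subsubsection{Known results}
Put $C_V=\int(1-e^{-V})$. Michelen and Perkins \cite{MP} proved strong spatial mixing for non-negative finite-range potentials at all activities below $e/C_V$. In dimension one it holds at every activity. Consequently (Lemma \ref{lem:range})
\begin{equation}\label{eq:range}
\rho_*\ge\frac{e}{(1+e)\,C_V}\quad\text{for all }d,\qquad\qquad\rho_*=\infty\quad\text{for }d=1 .
\end{equation}

The macroscopic equation associated with \eqref{eq:sys} is
\begin{equation}\label{eq:pde}
\partial_t\rho=\Delta P(\rho)-\dv\big[\rho\,(\Gamma*\rho)\big].
\end{equation}
It was derived by Varadhan \cite{Var} for $d=1$ and $\Gamma=0$. Butt\`a and Lebowitz \cite{BL} derived it in every dimension, for smooth solutions away from phase transitions and with a long-range pair potential. See also \cite{Uch}. For $\Gamma=0$ and small activity, Spohn \cite{Spohn} showed that the fluctuations of the stationary infinite system converge to an Ornstein--Uhlenbeck field.

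\subsection{Set-up and notations}
Throughout the paper, $\rho\in C^\infty([0,T]\times\T^d)$ is a solution of \eqref{eq:pde} with
\[
0<\rho<\rho_* .
\]
If $\Gamma=0$, every smooth $\rho_0$ with values in $(0,\rho_*)$ gives such a solution for all $T$, by parabolic theory and the maximum principle. For general $\Gamma$ it does so at least for small $T$. The \emph{fluctuation field} is
\[
\eta^n_t=\sqrt n\,(\nu^n_t-\rho_t).
\]
We write $H^k=H^k(\T^d)$ for the Sobolev spaces, $\norm\cdot_k$ for their norms and $\langle\cdot,\cdot\rangle$ for the action of a measure or distribution on a function. We fix an integer $m\ge2d+6$ and the real trigonometric basis $(e_k)_{k\in\Z^d}$.

The microscopic configuration is $\omega_t=\sum_i\delta_{Lx^i_t}$ on $\T_L$. For a function $h$ on $\T^d$ we set $h_L=h(\cdot/L)$. Let $\lambda_t=\varrho^{-1}(\rho_t)$. The \emph{local Gibbs measure} $\psi_t$ is the Gibbs measure on $\T_L$ with activity $\exp(\lambda_t)_L$. We fix $\bar z<z_*$ bounding all these activities, and we write
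\[
\cH_n(t)=\Ent\big(\mathrm{Law}(\omega_t)\,\big|\,\psi_t\big)
\]
for the relative entropy. It is not divided by $n$. We often use the entropy inequality $\E_\mu F\le\Ent(\mu|\psi)+\log\E_\psi e^F$.

Choose $r_0\le d^{-1/2}$ such that $V\ge V(0)/2$ on the ball $B(0,\sqrt d\,r_0)$. Let $\ell_0\in(r_0/2,r_0]$ be such that $L/\ell_0$ is a power of two. We denote by $\cD_j$ the dyadic partition of $\T_L$ into cubes of side $\ell_j=2^j\ell_0$. The cubes $c\in\cD_0$ are called \emph{cells}, and $y_c$ is the centre of $c$.

Positive constants $C$ and $a$ may depend on $d,V,\Gamma,\rho,T,K,m$, and may change from line to line. They never depend on $n$ or $t$. We always take $n$ large, and $L^{o(1)}=n^{o(1)}$ stands for a quantity bounded by $\exp(C(\log L)^{3/4})$. Finally,
\[
\mathfrak e_n=\max(1,L^{d-2})=\max(1,n^{1-2/d}).
\]

\section{Main result}

The expected limit of $\eta^n$ is the solution of
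\begin{equation}\label{eq:spde}
\partial_t\eta=\Delta\big(P'(\rho)\eta\big)-\dv\big[\eta\,(\Gamma*\rho)+\rho\,(\Gamma*\eta)\big]+\dv\big(\sqrt{2\rho}\,\xi\big),
\end{equation}
where $\xi$ is an $\R^d$-valued space-time white noise. On test functions the drift acts as
\[
A_th=P'(\rho_t)\Delta h+(\Gamma*\rho_t)\cdot\nabla h+\int\rho_t(x)\,\nabla h(x)\cdot\Gamma(x,\cdot)\dd x .
\]
For $s\le t$, let $S_{s,t}h$ solve $\partial_sS_{s,t}h+A_sS_{s,t}h=0$ with $S_{t,t}h=h$. This is a uniformly parabolic equation with smooth coefficients and a smoothing perturbation. Hence $S_{s,t}$ and its adjoint are uniformly bounded and strongly continuous on every Sobolev space.

\begin{definition}[Weak-mild solutions]
Let $\eta_0\in H^{-m}$ and $Z\in C([0,T],H^{-m+2})$ with $Z_0=0$. The weak-mild solution started at $\eta_0$ and driven by $Z$ is the path $\eta=\Phi(\eta_0,Z)$ given, for $h\in H^m$, by
\[
\langle\eta_t,h\rangle=\langle\eta_0,S_{0,t}h\rangle+\langle Z_t,h\rangle+\int_0^t\langle Z_s,A_sS_{s,t}h\rangle\dd s .
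\]
\end{definition}

\begin{proposition}[Uniqueness and continuity]\label{prop:Phi}
The map $\Phi$ is linear and bounded, with values in $C([0,T],H^{-m})$. Moreover, $\Phi(\eta_0,Z)$ is the only path in this space such that
\begin{equation}\label{eq:weak}
\langle\eta_t,h\rangle=\langle\eta_0,h\rangle+\int_0^t\langle\eta_s,A_sh\rangle\dd s+\langle Z_t,h\rangle,\qquad h\in C^\infty(\T^d).
\end{equation}
\end{proposition}

\begin{proof}
The first claim follows from the properties of $S$ and the boundedness of $A_s:H^m\to H^{m-2}$. Equation \eqref{eq:weak} says that $\tilde\eta=\eta-Z$ solves $\partial_t\tilde\eta=A_t^*\tilde\eta+A_t^*Z_t$. Duhamel's formula gives the solution $\Phi(\eta_0,Z)-Z$. Differentiating $s\mapsto\langle\tilde\eta_s,S_{s,t}h\rangle$ shows that there is no other.
\end{proof}

Let $M$ be the continuous centred Gaussian process in $H^{-m+2}$ with
\[
\E\big[\langle M_t,h\rangle\langle M_{t'},h'\rangle\big]=2\int_0^{t\wedge t'}\!\!\int\rho_s\,\nabla h\cdot\nabla h'\dd x\dd s .
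\]
By the solution of \eqref{eq:spde} started at $\eta_0$ we mean $\Phi(\eta_0,M)$, with $M$ independent of $\eta_0$.

\begin{theorem}\label{thm:main}
Let $d\le3$. Suppose that $\cH_n(0)=O(n^\theta)$ for some $\theta<1/2$, and that $\eta^n_0$ converges in law in $H^{-m}$ to some $\eta_0$. Then $\eta^n$ converges in law in $C([0,T],H^{-m})$ to the solution of \eqref{eq:spde} started at $\eta_0$.
\end{theorem}

The estimates behind this theorem hold in every dimension.

\begin{theorem}\label{thm:rate}
For every $d\ge1$,
\begin{gather}
\sup_{t\le T}\cH_n(t)\le n^{o(1)}\big(\cH_n(0)+\mathfrak e_n\big),\label{eq:entropy}\\
\E\Big[\sup_{t\le T}\norm{\nu^n_t-\rho_t}_{-m}\Big]\le C\,\E\norm{\nu^n_0-\rho_0}_{-m}+\frac C{\sqrt n}+n^{o(1)}\,\frac{\cH_n(0)+\mathfrak e_n}{n}.\label{eq:lln}
\end{gather}
\end{theorem}

\begin{cor}\label{cor:gibbs}
Let $d\le3$ and $K>\int\rho_0$, and let $\omega_0$ have law $\psi_0(\,\cdot\,|\,N\le Kn)$. Then Theorem \ref{thm:main} applies, and $\eta_0$ is the centred Gaussian field with $\E\langle\eta_0,h\rangle^2=\int\chi_0h^2$, where $\chi_t=\rho_t/P'(\rho_t)$. Moreover, the left side of \eqref{eq:lln} is $O(n^{-1/2})$.
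\end{cor}

\subsection{Discussion}
The profile $\rho$ need not be close to a constant, and the dynamics need not be reversible. The only restriction on the strength of $V$ is the mixing condition $\rho<\rho_*$, which by \eqref{eq:range} is void in dimension one. The limit $\eta_0$ in Theorem \ref{thm:main} need not be Gaussian. The entropy condition allows, for instance, conditioning $\psi_0$ on any event in $\{N\le Kn\}$ of probability at least $\exp(-n^\theta)$.

The limiting fluctuations are in general not those of $\psi_t$. In Corollary \ref{cor:gibbs} with $\Gamma=0$, differentiating $s\mapsto\int\chi_s(S_{s,t}h)^2$ gives
\[
\E\langle\eta_t,h\rangle^2=\int\chi_t\,h^2+\int_0^t\!\!\int(\Delta\rho_s-\partial_s\chi_s)\,(S_{s,t}h)^2\dd x\dd s .
\]
The last term describes correlations at macroscopic distances. It vanishes in equilibrium, and also for independent particles.

We do not treat singular potentials, phase transitions, or initial laws whose relative entropy is of order $n$, such as independent positions. For $d\ge4$ we obtain Theorem \ref{thm:rate} but no central limit theorem. In that case the corrections to local equilibrium, of relative size $L^{-2}$, are no longer small compared with $n^{-1/2}$.

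\subsection{Comparison with the existing literature}
Gaussian fluctuations are known for mean-field systems with regular or singular kernels \cite{FM,WZZ} and for moderately interacting systems \cite{Oel}. In these regimes the number of effective neighbours diverges. For strong interactions, the non-equilibrium results \cite{Var,BL,Uch}, and the recent one-dimensional work \cite{MS}, are laws of large numbers. The relative entropy method of Yau \cite{Yau}, on which \cite{BL} is based, gives $\cH_n(t)=o(n)$. For $d=3$, the bound \eqref{eq:entropy} replaces this by $n^{1/3+o(1)}$.

The replacement of a local observable by a multiple of the density field is the Boltzmann--Gibbs principle of Brox and Rost \cite{BR}. Extending it beyond equilibrium is a well-known difficulty, see \cite[Chapter 11]{KL}. Chang and Yau \cite{CY} did so for one-dimensional Ginzburg--Landau models. The work closest to ours is that of Jara and Menezes \cite{JM} on weakly asymmetric exclusion in $d\le3$. We take two ideas from it: an entropy bound of order $o(\sqrt n)$ is the right target, and a Feynman--Kac estimate with a time-dependent reference measure turns a static inequality into a bound on time integrals. Multiscale replacements go back to \cite{GJ}. Both \cite{CY} and \cite{JM} concern lattice models with product reference measures.

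Here the reference measure is not a product, and the number of particles in a cell is unbounded. The new ingredient is Proposition \ref{prop:static}, which deals with both difficulties. Its proof uses neither a spectral gap for the conservative dynamics nor the equivalence of ensembles. The tools of Appendix A are adapted from known ones: block dynamics under spatial mixing \cite{DSVW,MP}, birth-and-death couplings \cite{SS}, and concentration from covariance identities \cite{HP}.

\subsection{Strategy of the proof}
By It\^o's formula, $\eta^n=\Phi(\eta^n_0,M^n+R^n)$, where $M^n$ is a martingale. The main part of $R^n$ is the time integral of an observable $\cR$, the virial minus the linearized pressure. The same observable governs the growth of $\cH_n$. One static inequality for $\cR$ therefore gives both theorems.

To prove it, we write $\cR$ as a divergence with respect to the operation of adding a particle. Its expectation against a density $f$ then involves $f(\omega+\delta_y)$, integrated in $y$ against a random field $q(y,\omega)$. The choice of $P$ makes $q$ almost centred, so its averages over large cubes are small. With $\omega$ frozen, we move the extra particle $y$ so as to replace $q$ by such an average. The cost is a Dirichlet form.

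The extra particle cannot be moved cheaply through a crowded cell. We therefore stop the averaging at the largest dyadic cubes containing no such cell. Since only $y$ moves, this random partition is never differentiated. A crowded cell creates $O(\log L)$ additional cubes, while its entropy cost is much larger than $\log L$. This closes the estimate.

\section{Proofs}

We first derive the equation for $\eta^n$. We then prove the static inequality, and finally the two theorems.

\subsection{A weak-mild formulation satisfied by the fluctuation field}
For a vector field $w$ on $\T^d$ and a configuration $\omega=\sum_i\delta_{y_i}$ on $\T_L$, the virial is
\begin{equation}\label{d:virial}
\cV(w)=\sum_i(\dv w)_L(y_i)-\frac L2\sum_{i\ne j}\nabla V(y_i-y_j)\cdot\big(w_L(y_i)-w_L(y_j)\big).
\end{equation}
With $\nu=n^{-1}\sum_i\delta_{y_i/L}$, we set
\[
\cR_t(w)=\cV(w)-n\int P(\rho_t)\dv w-n\,\big\langle\nu-\rho_t,\,P'(\rho_t)\dv w\big\rangle .
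\]
Inside time integrals, observables with index $s$ are evaluated at $\omega_s$.

\begin{lemma}\label{lem:mild}
We have $\eta^n=\Phi(\eta^n_0,M^n+R^n)$, where
\begin{align*}
\langle M^n_t,h\rangle&=\sqrt{\frac2n}\,\sum_i\int_0^t\nabla h(x^i_s)\cdot\mathrm dB^i_s,\\
\langle R^n_t,h\rangle&=\frac1{\sqrt n}\int_0^t\Big(\cR_s(\nabla h)+\big\langle\eta^n_s,\nabla h\cdot(\Gamma*\eta^n_s)\big\rangle\Big)\dd s .
\end{align*}
The sequence $(M^n)$ is tight in $C([0,T],H^{-m+2})$, and $\E\sup_{t\le T}\norm{M^n_t}_{-m+2}^2\le C$.
\end{lemma}

\begin{proof}
Since $\nabla V$ is odd, It\^o's formula gives
\[
\mathrm d\langle\nu^n_t,h\rangle=\frac1n\cV(\nabla h)\dd t+\big\langle\nu^n_t,\nabla h\cdot(\Gamma*\nu^n_t)\big\rangle\dd t+\frac1{\sqrt n}\dd\langle M^n_t,h\rangle .
\]
Subtracting \eqref{eq:pde}, we obtain \eqref{eq:weak} with $Z=M^n+R^n$, and Proposition \ref{prop:Phi} applies. The bracket of $\langle M^n,e_k\rangle$ is $2\int_0^t\langle\nu^n_s,|\nabla e_k|^2\rangle\dd s$, whose derivative is at most $C|k|^2$. Each mode is therefore tight, and Doob's inequality gives $\E\sup_t\langle M^n_t,e_k\rangle^2\le C|k|^2$. This is summable against $(1+|k|^2)^{2-m}$, which proves the last two claims.
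\end{proof}

\subsection{Controlling the remainder term}\label{ss:static}
Let $\cC$ be the set of functions $g$ of the configuration which vanish for $N>Kn$ and are, for each $N$, of class $H^1$ in the positions. We write $|\nabla g|^2=\sum_i|\nabla_{y_i}g|^2$.

\begin{proposition}\label{prop:static}
Let $t\in[0,T]$, and let $w$ lie in a fixed bounded subset of $C^3(\T^d,\R^d)$. There is a function $W=W^w_t\ge0$, measurable in $(t,\omega)$ and bounded on $[0,T]\times\{N\le Kn\}$, such that
\begin{gather}
\big|\E_{\psi_t}[g^2\,\cR_t(w)]\big|\le\tfrac12L^2\,\E_{\psi_t}|\nabla g|^2+\E_{\psi_t}[g^2\,W]\qquad\text{for all }g\in\cC,\label{eq:staticA}\\
\log\E_{\psi_t}\exp\Big(\frac{W}{C\kappa}\Big)\le L^{o(1)}\,\mathfrak e_n,\qquad\text{where }\kappa=(\log L)^{2/3}.\label{eq:staticB}
\end{gather}
\end{proposition}

The proof occupies this subsection, in which $\E$ means $\E_{\psi_t}$, $z$ is the activity of $\psi_t$, and $\cR=\cR_t(w)$. By density we may assume that $g$ is $C^1$. Put
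\[
r(y,\omega)=z(y)\,e^{-V*\omega(y)},\qquad D_yF(\omega)=F(\omega+\delta_y)-F(\omega),
\]
and, for a bounded measurable function $u(y,\omega)$,
\[
D^*u(\omega)=\sum_{y\in\omega}u(y,\omega-\delta_y)-\int r(y,\omega)\,u(y,\omega)\dd y .
\]
The definition of a Gibbs measure gives the Georgii--Nguyen--Zessin identity \cite{NZ}, in the two equivalent forms
\begin{equation}\label{eq:gnz}
\E\sum_{y\in\omega}u(y,\omega-\delta_y)=\E\int r\,u\dd y,\qquad\E[F\,D^*u]=\E\int r\,u\,D_yF\dd y .
\end{equation}
In particular the intensity of $\omega$ is $\E\,r(y,\omega)$. It is at most $\bar z$, and by Jensen's inequality it is at least a constant $c_0>0$. Since $V\ge0$, the $k$-point correlation function is at most
\begin{equation}\label{eq:ruelle}
\bar z^{\,k}\,e^{-U(y_1,\dots,y_k)} .
\end{equation}

\subsubsection{Truncation and representation}
Let $N_c$ be the number of particles within distance $1$ of the cell $c$. We call $c$ \emph{crowded} if $N_c>\kappa$, and we set
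\[
\cB=\sum_{c\text{ crowded}}N_c^2 .
\]

\begin{lemma}\label{lem:crowded}
For some $a>0$ we have $\E e^{a\cB}=1+O(L^{-k})$ for every $k$. In particular $\E\cB^2=O(L^{-k})$ for every $k$.
\end{lemma}

\begin{proof}
Considering the fullest cell near a crowded one, we get $\cB\le C\cB'$, where $\cB'=\sum_c\omega(c)^2\one_{\omega(c)>\kappa/C}$. By \eqref{eq:ruelle} and the choice of $\ell_0$, the probability that distinct cells $c_i$ contain $k_i$ particles is at most $\prod_i\bar z^{\,k_i}e^{-V(0)k_i(k_i-1)/4}/k_i!$. We bound $e^{a\cB'}$ by $\prod_c(1+e^{a\omega(c)^2}\one_{\omega(c)>\kappa/C})$ and expand the product. For $a=V(0)/8$ this gives
\[
\E e^{a\cB'}\le\Big(1+\sum_{k>\kappa/C}\frac{\bar z^{\,k}}{k!}\,e^{ak^2-V(0)k(k-1)/4}\Big)^{\#\cD_0}\le\exp\big(CL^de^{-\kappa^2/C}\big).
\]
Since $\kappa^2/\log L\to\infty$, the claims follow.
\end{proof}

Grouping the terms of $\cR$ according to the cell containing $y_i$, we write $\cR=\text{const}+\sum_cF_c$. The function $F_c$ depends only on the particles within distance $1$ of $c$, and
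\[
|F_c|\le CN_c^2,\qquad|D_yF_c|\le C(1+N_c).
\]
Let $\tilde F_c=F_c\min\{1,(2-N_c/\kappa)_+\}$ and $F=\sum_c\tilde F_c$. Then
\[
|D_y\tilde F_c|\le C\kappa\,\one_{\dist(y,c)\le1},\qquad\Big|F-\sum_cF_c\Big|\le C\cB .
\]
Lemma \ref{lem:loceq} states that $\E\cR=O(L^{d-2})$ and that $\Cov(\cR,\omega(c))=O(L^{-1})$ for each cell. Together with Lemma \ref{lem:crowded}, this yields
\begin{equation}\label{eq:trunc}
|\cR-(F-\E F)|\le C\cB+CL^{d-2},\qquad|\Cov(F,\omega(c))|\le C/L .
\end{equation}

We apply Lemma \ref{lem:rep} to each $\tilde F_c$, with the weight $C\kappa e^{-a_0|y-y_c|}$, and sum over $c$. We obtain $F-\E F=D^*u$, where $u$ and $q=ru$ satisfy
\begin{equation}\label{eq:q}
|u|+|q|\le C\kappa,\qquad|D_{y'}q(y,\cdot)|\le C\kappa\,e^{-a_0|y-y'|/4}.
\end{equation}
For the second bound we used $|D_{y'}r(y,\cdot)|\le\bar z\,\one_{|y-y'|\le1}$ and
\[
\max(|y-y_c|,|y'-y_c|)\ge\tfrac14|y-y'|+\tfrac12|y-y_c| .
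\]
Let $q_Q(\omega)$ be the average of $q(\cdot,\omega)$ over a dyadic cube $Q$. By \eqref{eq:gnz} we have $\E\int_cq=\Cov(F,\omega(c))$. Hence \eqref{eq:trunc} and \eqref{eq:q} give
\begin{equation}\label{eq:qQ}
|\E q_Q|\le C/L,\qquad|D_yq_Q|\le C\kappa/|Q| .
\end{equation}

\subsubsection{A random dyadic partition}
Consider the three centred random measures
\[
Y^1=\omega-\E r\dd y,\qquad Y^2=(r-\E r)\dd y,\qquad Y^3=\kappa^{-1}(q-\E q)\dd y .
\]
For a dyadic cube $Q$, define
\[
X_Q=1+\sum_{\alpha=1}^3\min\Big\{\frac{Y^\alpha(Q)^2}{|Q|},\,|Y^\alpha(Q)|\Big\}.
\]
Since $|Y^3(Q)|\le C|Q|$, it follows from \eqref{eq:qQ} that
\begin{equation}\label{eq:qX}
|Q|\,q_Q^2\le C\kappa^2X_Q+C|Q|L^{-2}.
\end{equation}

Let $j_*$ be the largest $j$ such that $\ell_j\le L\exp(-(\log L)^{3/4})$. Start from $\cD_{j_*}$, and keep subdividing every cube that contains a crowded cell and is not itself a cell. Call the resulting partition $\cP(\omega)$. Its elements are the crowded cells and certain cubes containing no crowded cell. We call the latter \emph{clear}. There are at most $\cB/\kappa^2$ crowded cells, and each causes at most $j_*\le C\log L$ subdivisions. Therefore
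\begin{equation}\label{eq:count}
\#\cP(\omega)\le L^{o(1)}+C\cB .
\end{equation}

\begin{lemma}\label{lem:cubes}
There is $a>0$ such that, for every deterministic dyadic partition $\cP$,
\begin{equation}\label{eq:cubes}
\log\E\exp\Big(a\sum_{Q\in\cP}X_Q\Big)\le C\,\#\cP .
\end{equation}
Moreover, $\log\E\exp\big(a\sum_{Q\in\cP(\omega)}X_Q\big)\le L^{o(1)}$.
\end{lemma}

\begin{proof}
Let $|t_Q|\le\ell_0^{-d/2}$ for $Q\in\cP$. By \eqref{eq:q}, for each $\alpha$,
\[
\Big|D_y\sum_Qt_QY^\alpha(Q)\Big|\le h(y):=C\sum_Q|t_Q|\int_Qe^{-a_0|y-y'|/4}\dd y' .
\]
The function $h$ is a weight in the sense of Appendix A, with $\norm h_\infty\le C$ and $\int h^2\le C\sum_Q|Q|t_Q^2$. Lemmas \ref{lem:conc} and \ref{lem:quad}, and H\"older's inequality over $\alpha$, give \eqref{eq:cubes}.

A dyadic refinement of $\cD_{j_*}$ with $k$ elements corresponds to a forest whose number of vertices is determined by $k$ and is at most $2k$. The forest is specified by marking its leaves in depth-first order, so there are at most $4^k$ such refinements. Summing \eqref{eq:cubes} over all of them, we find for a large constant $C'$ that
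\[
\E\exp\Big(a\sum_{Q\in\cP(\omega)}X_Q-C'\,\#\cP(\omega)\Big)\le\sum_{k\ge1}4^ke^{(C-C')k}\le1 .
\]
The second claim follows, for a smaller $a$, from \eqref{eq:count}, Lemma \ref{lem:crowded} and H\"older's inequality.
\end{proof}

We now average $u$ over the clear cubes. For any dyadic cube $Q$, let
\[
v_Q(\omega)=\int_Qq(y,\omega)\dd y\Big/\int_Qr(y,\omega)\dd y .
\]
Set $v(y,\omega)=v_Q(\omega)$ if $y$ lies in a clear cube $Q\in\cP(\omega)$, and $v(y,\omega)=u(y,\omega)$ if $y$ lies in a crowded cell. Since $v_Q$ is a weighted average of $u$, both $|v_Q|$ and $|v|$ are at most $C\kappa$. We estimate separately the two terms of
\begin{equation}\label{eq:split}
F-\E F=D^*v+D^*(u-v).
\end{equation}

\subsubsection{A pointwise bound on the averaged part}

\begin{lemma}\label{lem:avg}
For every configuration,
\[
|D^*v|\le C\kappa\Big(\cB+\sum_{Q\in\cP(\omega)}X_Q\Big)+CL^{d-2}.
\]
\end{lemma}

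\begin{proof}
For $y\in\omega$, the partitions $\cP(\omega-\delta_y)$ and $\cP(\omega)$ coincide unless $y$ is within distance $1$ of a crowded cell. There are at most $\cB$ such particles, and the crowded cells have total volume at most $\cB$. Hence $|D^*v|\le C\kappa\cB+\sum_{Q\text{ clear}}|Z_Q|$, where
\[
Z_Q=\sum_{y\in\omega\cap Q}v_Q(\omega-\delta_y)-v_Q(\omega)\int_Qr .
\]
It suffices to show that $|Z_Q|\le C\kappa X_Q+C|Q|L^{-2}$.

Suppose first that $|Y^1(Q)|+|Y^2(Q)|\ge c_0|Q|/2$. Then $\omega(Q)+|Q|\le CX_Q$, and the bound $|v_Q|\le C\kappa$ is enough.

Otherwise $\int_Qr\ge c_0|Q|/2$ and $\omega(Q)\le C|Q|$. In particular $|v_Q|\le C|q_Q|$. Marking by a minus sign the quantities evaluated at $\omega-\delta_y$, we have
\[
|v_Q-v_Q^-|=\frac{\big|\int_Q(q-q^-)-v_Q^-\int_Q(r-r^-)\big|}{\int_Qr}\le\frac{C\kappa}{|Q|}.
\]
Moreover $\omega(Q)-\int_Qr=Y^1(Q)-Y^2(Q)$, and in the present case the square of this quantity is at most $C|Q|X_Q$. Thus
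\[
|Z_Q|\le C\kappa+C|q_Q|\sqrt{|Q|X_Q}\le C\kappa X_Q+C\kappa^{-1}|Q|\,q_Q^2,
\]
and \eqref{eq:qX} concludes the proof.
\end{proof}

\subsubsection{Moving the extra particle}

\begin{lemma}\label{lem:move}
There is a constant $C$ such that, with $\theta_j=e^{C\kappa}(\ell_j/L)^2$,
\[
\big|\E[g^2D^*(u-v)]\big|\le\tfrac12L^2\,\E|\nabla g|^2+\E\Big[g^2\sum_{j\le j_*}\theta_j\Big(L^{d-2}+\sum_{Q\in\cD_j}X_Q\Big)\Big].
\]
\end{lemma}

\begin{proof}
Fix $\omega$, and put $\gamma=r(u-v)$ and $f(y)=g^2(\omega+\delta_y)$. The function $\gamma$ vanishes on crowded cells and has integral zero on each clear cube. By \eqref{eq:gnz},
\begin{equation}\label{eq:move1}
\E[g^2D^*(u-v)]=\E\sum_{Q\text{ clear}}\int_Q\gamma f\dd y .
\end{equation}
Let $Q$ be clear. For a dyadic cube $Q'$, denote by $\hat Q'$ its parent, and by $\gamma_{Q'}$ and $f_{Q'}$ the averages of $\gamma$ and $f$ over $Q'$. Telescoping $f-f_Q$ along the dyadic subcubes of $Q$ gives
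\[
\int_Q\gamma f=\sum_{c\subset Q}\int_c\gamma\,(f-f_c)+\sum_{Q'\subsetneq Q}|Q'|\,\gamma_{Q'}\,(f_{Q'}-f_{\hat Q'}).
\]
By the $L^1$ Poincar\'e inequality, for $Q'\in\cD_j$,
\[
\int_c|f-f_c|\le C\int_c|\nabla f|,\qquad|Q'|\,|f_{Q'}-f_{\hat Q'}|\le C\ell_j\int_{\hat Q'}|\nabla f| .
\]
Since $Q$ contains no crowded cell, $r\ge e^{-C\kappa}$ on $Q$. Hence $|\gamma_{Q'}|\le|q_{Q'}|+e^{C\kappa}|q_Q|$. We also have $|\gamma|\le C\kappa$. Define
\[
J(y,\omega)=\sum_{j\le j_*}\ell_j\sum_{Q'\in\cD_j:\ y\in\hat Q'}\Big(|q_{Q'}(\omega)|+\frac1{|Q'|}\Big).
\]
This function is constant on cells and bounded below by a positive constant. The sum of the sides of the dyadic subcubes of $Q$ containing a given point is at most twice the side of $Q$. The preceding bounds therefore give
\[
\Big|\int_Q\gamma f\Big|\le e^{C\kappa}\int_QJ(y,\omega)\,|\nabla f(y)|\,r(y,\omega)\dd y ,
\]
where the factor $r$ was inserted using its lower bound.

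By \eqref{eq:qQ}, $J(y,\omega)\le C\kappa J(y,\omega+\delta_y)$. Also, if $y$ lies in a clear cube, its cell contains at most $\kappa+1$ particles of $\omega+\delta_y$. We insert these facts in \eqref{eq:move1} and use the first identity in \eqref{eq:gnz}. Writing $\sum'$ for the sum over the particles whose cell contains at most $\kappa+1$ particles, we get
\begin{align*}
\big|\E[g^2D^*(u-v)]\big|&\le e^{C\kappa}\,\E\sideset{}{'}\sum_iJ(y_i,\omega)\,|g|\,|\nabla_{y_i}g|\\
&\le\tfrac12L^2\,\E|\nabla g|^2+e^{C\kappa}L^{-2}\,\E\Big[g^2\int J(y,\omega)^2\dd y\Big].
\end{align*}
Finally, the Cauchy--Schwarz inequality and \eqref{eq:qX} yield
\[
\int J^2\dd y\le C\kappa^2\log L\sum_{j\le j_*}\ell_j^2\Big(L^{d-2}+\sum_{Q\in\cD_j}X_Q\Big),
\]
and the prefactor is at most $e^{C\kappa}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:static}]
By the choice of $j_*$, the sum $\sum_{j\le j_*}\theta_j$ tends to zero. Hence \eqref{eq:trunc}, \eqref{eq:split} and Lemmas \ref{lem:avg} and \ref{lem:move} give \eqref{eq:staticA} with
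\[
W=C\kappa\cB+C\kappa\sum_{Q\in\cP(\omega)}X_Q+CL^{d-2}+\sum_{j\le j_*}\theta_j\sum_{Q\in\cD_j}X_Q .
\]
For the same reason, H\"older's inequality and \eqref{eq:cubes} give
\[
\log\E\exp\Big(\sum_{j\le j_*}\theta_j\sum_{Q\in\cD_j}X_Q\Big)\le C\sum_{j\le j_*}\theta_j\,\#\cD_j\le e^{C\kappa}\sum_{j\le j_*}\Big(\frac L{\ell_j}\Big)^{d-2}\le L^{o(1)}\mathfrak e_n .
\]
Lemmas \ref{lem:crowded} and \ref{lem:cubes} control the first two terms of $W$. One more application of H\"older's inequality proves \eqref{eq:staticB}. Measurability and boundedness are clear from the construction.
\end{proof}

\subsection{Proving Theorems \ref{thm:main} and \ref{thm:rate}}
We may assume that $\cH_n(0)<\infty$ and that the particles are labelled uniformly at random. Let $\bbP$ be the law of \eqref{eq:sys}, and let $\E$ again denote its expectation. Let $\bbQ$ be the law of the system started from $\psi_0$ in which $\Gamma*\nu^n_t$ is replaced by $b_t=\Gamma*\rho_t$. In microscopic coordinates, the generator of the latter is
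\[
\cA_t=\sum_i\Big(L^2\Delta_{y_i}-L^2\nabla_{y_i}U\cdot\nabla_{y_i}+L\,(b_t)_L(y_i)\cdot\nabla_{y_i}\Big).
\]

\subsubsection{A Feynman--Kac estimate}
We identify $\psi_t$ with its Lebesgue density and set $\cJ_t=(\cA_t^*\psi_t-\partial_t\psi_t)/\psi_t$, so that $\E_{\psi_t}\cJ_t=0$. With $w_t=\nabla\lambda_t-b_t$, we have
\[
\cA_t^*\psi_t=L\sum_i\dv_{y_i}\big(\psi_t\,(w_t)_L(y_i)\big)=\psi_t\big[\cV(w_t)+\langle\omega,(w_t\cdot\nabla\lambda_t)_L\rangle\big].
\]
Since $p'=\varrho$, equation \eqref{eq:pde} reads $\partial_t\rho=\dv(\rho w)$. Dividing by $\varrho'(\lambda)$ gives $\partial_t\lambda=w\cdot\nabla\lambda+P'(\rho)\dv w$. As $\partial_t\log\psi_t$ equals $\langle\omega,(\partial_t\lambda_t)_L\rangle$ up to a constant, we conclude that
\[
\cJ_t=\cR_t(w_t)-\E_{\psi_t}\cR_t(w_t).
\]
The last term is $O(L^{d-2})$ by Lemma \ref{lem:loceq}. So Proposition \ref{prop:static} also holds with $\cJ_t$ in place of $\cR_t(w)$, for a function which we call $W^0_t$.

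\begin{lemma}\label{lem:fk}
Let $\norm w_{C^3}\le1$. Let $O_s$ be either $0$ or one of the two functions $\pm\cR_s(w)-W^w_s$. Then, for $t\le T$ and every measurable $G\ge0$,
\[
\E_\bbQ\Big[\one_{N\le Kn}\,G(\omega_t)\exp\int_0^t\big(O_s-\tfrac12W^0_s\big)\dd s\Big]\le\big(\E_{\psi_t}G^2\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
The number of particles is conserved, and the potential $O_s-\frac12W^0_s$ is bounded on $\{N\le Kn\}$. By the Feynman--Kac formula the left side equals $\E_{\psi_t}[g_tG]$. Here $g_0=\one_{N\le Kn}$, and $g_s\psi_s$ is the weak solution of
\[
\partial_s(g_s\psi_s)=\cA_s^*(g_s\psi_s)+\big(O_s-\tfrac12W^0_s\big)g_s\psi_s .
\]
In particular $g_s\in\cC$ for almost every $s$. Using $2g\cA_sg=\cA_s(g^2)-2L^2|\nabla g|^2$, the energy identity for this equation is
\[
\frac{\mathrm d}{\mathrm ds}\E_{\psi_s}g_s^2=-2L^2\,\E_{\psi_s}|\nabla g_s|^2+\E_{\psi_s}\big[g_s^2\,(2O_s+\cJ_s-W^0_s)\big].
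\]
By \eqref{eq:staticA} the right side is non-positive. Thus $\E_{\psi_t}g_t^2\le1$, and the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\subsubsection{The entropy bound}
Write $\mathcal K_n(t)$ for the relative entropy of $\bbP$ with respect to $\bbQ$ on the time interval $[0,t]$.

\begin{lemma}\label{lem:entropy}
For $t\le T$ and $\norm w_{C^3}\le1$,
\[
\cH_n(t)+\mathcal K_n(t)+\E\norm{\eta^n_t}^2_{-d}+\E W^0_t(\omega_t)+\E W^w_t(\omega_t)\le L^{o(1)}\big(\cH_n(0)+\mathfrak e_n\big).
\]
\end{lemma}

\begin{proof}
Take $O=0$ and $G=e^{\varphi/2}$ in Lemma \ref{lem:fk}, with $\varphi$ bounded. The entropy inequality on path space gives
\[
\E\varphi(\omega_t)-\log\E_{\psi_t}e^\varphi\le2\mathcal K_n(t)+\int_0^t\E W^0_s\dd s .
\]
The supremum of the left side over $\varphi$ is $\cH_n(t)$. By Girsanov's theorem and $N\le Kn$,
\[
\mathcal K_n(t)=\cH_n(0)+\frac14\,\E\int_0^t\sum_i\big|\Gamma*(\nu^n_s-\rho_s)(x^i_s)\big|^2\dd s\le\cH_n(0)+C\int_0^t\E\norm{\eta^n_s}_{-d}^2\dd s .
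\]
In particular $\cH_n$ is bounded on $[0,T]$ for each $n$.

Next, let $Y=\langle\omega,(e_k)_L\rangle-\E_{\psi_s}\langle\omega,(e_k)_L\rangle$. Lemma \ref{lem:conc} with a constant weight and Lemma \ref{lem:quad} give $\E_{\psi_s}\exp(a\min\{Y^2/n,|Y|\})\le C$, uniformly in $k$. Under $\bbP$ we have $|Y(\omega_s)|\le Cn$, so that $\E Y(\omega_s)^2\le Cn(1+\cH_n(s))$. By Lemma \ref{lem:thermo}, $Y(\omega_s)$ differs from $\sqrt n\langle\eta^n_s,e_k\rangle$ by $O(L^{d-2})$. Summing over $k$, we obtain
\[
\E\norm{\eta^n_s}_{-d}^2\le C\big(1+\cH_n(s)+L^{d-4}\big).
\]
Finally, \eqref{eq:staticB} and the entropy inequality give
\[
\E W^0_s+\E W^w_s\le C\kappa\big(\cH_n(s)+L^{o(1)}\mathfrak e_n\big).
\]
Altogether, $\cH_n(t)\le2\cH_n(0)+L^{o(1)}\mathfrak e_n+C\kappa\int_0^t\cH_n(s)\dd s$. Since $e^{C\kappa T}\le L^{o(1)}$, Gronwall's lemma bounds $\cH_n$. The other terms are then bounded by the displays above.
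\end{proof}

\subsubsection{The Boltzmann--Gibbs principle}

\begin{lemma}\label{lem:bg}
We have
\[
\E\Big[\sup_{t\le T}\norm{R^n_t}_{-m+2}\Big]\le n^{-1/2+o(1)}\big(\cH_n(0)+\mathfrak e_n\big).
\]
\end{lemma}

\begin{proof}
Let $\norm w_{C^3}\le1$, and put $I_t=\int_0^t\cR_s(w)\dd s$ and $t_j=jT/n^2$ for $1\le j\le n^2$. We apply Lemma \ref{lem:fk} with $G=1$, for both signs and every $t_j$. Since $W^w$ and $W^0$ are non-negative, this gives
\[
\E_\bbQ\Big[\one_{N\le Kn}\exp\Big(\max_j|I_{t_j}|-\int_0^T\big(W^w_s+\tfrac12W^0_s\big)\dd s\Big)\Big]\le2n^2 .
\]
On $\{N\le Kn\}$ we have $|\cR_s(w)|\le Cn^2$, so $\sup_t|I_t|\le\max_j|I_{t_j}|+C$. The entropy inequality and Lemma \ref{lem:entropy} yield
\[
\E\sup_{t\le T}|I_t|\le C\log n+\mathcal K_n(T)+\int_0^T\E\big[W^w_s+W^0_s\big]\dd s\le L^{o(1)}\big(\cH_n(0)+\mathfrak e_n\big).
\]
The map $w\mapsto\cR_s(w)$ is linear, and
\[
|\langle\eta,\nabla h\cdot(\Gamma*\eta)\rangle|\le C\norm\eta_{-d}^2\norm h_{d+1}.
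\]
Using Lemma \ref{lem:entropy} once more, we get
\[
\E\sup_{t\le T}|\langle R^n_t,e_k\rangle|\le(1+|k|)^{d+3}\,n^{-1/2+o(1)}\big(\cH_n(0)+\mathfrak e_n\big).
\]
It remains to multiply by $(1+|k|)^{2-m}$ and to sum over $k$. The sum converges because $m\ge2d+6$.
\end{proof}

\subsubsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
The bound \eqref{eq:entropy} is contained in Lemma \ref{lem:entropy}. The bound \eqref{eq:lln} follows from Lemmas \ref{lem:mild} and \ref{lem:bg} and the boundedness of $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $d\le3$ we have $\mathfrak e_n\le n^{1/3}$. By Lemma \ref{lem:bg}, $R^n$ tends to zero in probability in $C([0,T],H^{-m+2})$. Since $\Phi$ is continuous, it suffices to show that $(\eta^n_0,M^n)$ converges in law to a pair $(\eta_0,M)$ with independent components. This sequence is tight by Lemma \ref{lem:mild}.

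Let $s\mapsto h_s$ be a step function with values in $C^\infty(\T^d)$, and let $X^n_t=\int_0^t\langle\mathrm dM^n_s,h_s\rangle$. The bracket of this martingale at time $T$ is $2\int_0^T\langle\nu^n_s,|\nabla h_s|^2\rangle\dd s$. It is bounded, and by Lemma \ref{lem:entropy} it converges in probability to $\sigma^2=2\int_0^T\!\int\rho_s|\nabla h_s|^2$. The process $\exp(iX^n_t+\frac12\langle X^n\rangle_t)$ is a bounded martingale. Hence $\E[e^{iX^n_T}\,|\,\omega_0]\to e^{-\sigma^2/2}$ in $L^1$. This identifies the limit of $M^n$ and shows that it is independent of $\eta_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gibbs}]
Lemmas \ref{lem:conc} and \ref{lem:thermo} give $\psi_0(N>Kn)\le e^{-an}$. Hence $\cH_n(0)\to0$, and the conditioning does not affect the limit of $\eta^n_0$. Both claims now follow from Lemma \ref{lem:initial} and the two theorems.
\end{proof}

\appendix

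\section{Gibbs measures and birth-and-death dynamics}

In this appendix $\E$ is the expectation for a Gibbs measure on $\T_L$ with activity $z\le\bar z<z_*$. The constants depend only on $d$, $V$ and $\bar z$, and $r,D,D^*$ are as in Subsection \ref{ss:static}. Conditionally on the configuration $\omega'$ outside a ball $B$, the configuration inside $B$ is Gibbs with activity $z\one_Be^{-V*\omega'}\le\bar z$. Thus \eqref{d:ssm} applies to conditional laws.

The next proof fixes a constant $a_0>0$. We call $h:\T_L\to[0,\infty)$ a \emph{weight} if $h(y')\le e^{a_0|y-y'|}h(y)$ for all $y,y'$.

\begin{lemma}[Representation]\label{lem:rep}
Suppose that $|D_yF(\omega)|\le h(y)$ for all $y$ and $\omega$, where $h$ is a weight. Then $F-\E F=D^*u$ for a function $u$ such that
\[
|u(y,\cdot)|\le Ch(y),\qquad|D_{y'}u(y,\cdot)|\le C\min\{h(y),h(y')\}.
\]
\end{lemma}

\begin{proof}
Let $R$ be a large constant and $a_0=\log2/(2R+1)$. Let $\Pi_x$ be the conditional expectation given the configuration outside $B=B(x,R)$, and let $\Pi=L^{-d}\int\Pi_x\dd x$.

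\emph{Step 1: reduction to balls.} If $y\in B$, then $D_y\Pi_xF=0$. If $\dist(y,B)>1$, then $|D_y\Pi_xF|\le h(y)$. In the remaining case, adding $y$ changes the activity in $B$ only within distance $1$ of $y$. By \eqref{d:ssm}, the two conditional laws can be coupled so that they agree outside $B(y,R^{1/(2d)})$, except with probability $CR^d\exp(-aR^{1/(2d)})$. By \eqref{eq:ruelle} and the Cauchy--Schwarz inequality, the expected number of points at which they disagree is at most $C\sqrt R$. Since $h\le2h(y)$ on $B$, we get $|D_y\Pi_xF|\le(1+C\sqrt R)h(y)$.

For given $y$, this last case concerns a set of $x$ of volume at most $CR^{d-1}$. Fixing $R$ large, we obtain
\[
|D_y\Pi F|\le\Big(1-\frac{|B(0,R)|-CR^{d-1/2}}{L^d}\Big)h(y)\le(1-L^{-d})\,h(y).
\]
A centred function whose differences are bounded by $\varepsilon$ is bounded by $\varepsilon(N+\E N)$. Hence the series $G=L^{-d}\sum_{k\ge0}\Pi^k(F-\E F)$ converges, and
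\[
|D_yG|\le h(y),\qquad F-\E F=\int(G-\Pi_xG)\dd x .
\]

\emph{Step 2: a single ball.} Freeze the configuration outside $B$. Inside $B$, let particles die at rate $1$ and be born with intensity $r(y,\omega)\dd y$. This process has generator $-D^*(\one_BD\,\cdot\,)$ and is reversible for the conditional Gibbs law. It returns to the empty configuration in finite mean time, so its semigroup satisfies $T_tG\to\Pi_xG$.

We construct it by proposing births with intensity $\bar z\one_B\dd y$, each with an exponential lifetime and a uniform mark. A proposal is accepted if its mark is at most $r/\bar z$. For $y\in B$, run the processes started from $\omega$ and $\omega+\delta_y$ with the same proposals and lifetimes. They can differ only at $y$ and at proposals, and only until the corresponding lifetimes expire. The number $\mathsf n_t$ of such points is an $M/M/\infty$ queue started at $1$. The two processes coincide after the first time $\tau$ at which $\mathsf n_\tau=0$. The quantity $\E\int_0^\tau\mathsf n_t\dd t$ is a finite constant, since the queue is positive recurrent with a Poisson invariant law. Therefore, for any function $G'$,
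\begin{equation}\label{eq:queue}
\int_0^\infty|D_yT_tG'|\dd t\le C\sup_{y''\in B}\norm{D_{y''}G'}_\infty,\qquad y\in B .
\end{equation}
It follows that $G-\Pi_xG=D^*u_x$, where $u_x(y,\cdot)=\one_B(y)\int_0^\infty D_yT_tG\dd t$. The function $u=\int u_x\dd x$ satisfies $F-\E F=D^*u$ and $|u(y,\cdot)|\le Ch(y)$.

In particular $|D_{y'}u(y,\cdot)|\le Ch(y)$, and this is at most $Ch(y')$ if $|y-y'|\le2R+1$. Otherwise, $y'$ is at distance more than $1$ from every ball $B$ containing $y$. Then $D_{y'}$ commutes with $T_t$. We apply \eqref{eq:queue} to $G'=D_{y'}G$, which is bounded by $h(y')$, and obtain $|D_{y'}u(y,\cdot)|\le Ch(y')$.
\end{proof}

\begin{lemma}[Covariance and concentration]\label{lem:conc}
If $|D_yF|\le h(y)$ for a weight $h$, then for every $G$ with bounded differences
\[
|\Cov(F,G)|\le C\int h(y)\,\norm{D_yG}_\infty\dd y .
\]
Moreover, $\log\E e^{F-\E F}\le Ce^{\norm h_\infty}\int h^2$.
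\end{lemma}

\begin{proof}
By Lemma \ref{lem:rep} and \eqref{eq:gnz}, $\Cov(F,G)=\E\int ru\,D_yG\dd y$. This gives the first bound. The identity also holds for $G=e^{sF}$ with $s\in[0,1]$, since $N$ has all exponential moments. As $|D_ye^{sF}|\le h(y)e^{\norm h_\infty}e^{sF}$, the derivative of $s\mapsto\log\E e^{s(F-\E F)}$ is at most $Ce^{\norm h_\infty}\int h^2$.
\end{proof}

\begin{lemma}\label{lem:quad}
Let $Y_1,\dots,Y_k$ be random variables and let $\sigma_1,\dots,\sigma_k\ge\sigma_0>0$. Suppose that $\log\E\exp(\sum_it_iY_i)\le C_1\sum_i\sigma_i^2t_i^2$ whenever all $|t_i|\le1/\sigma_0$. Then
\[
\log\E\exp\Big(a\sum_i\min\{Y_i^2/\sigma_i^2,|Y_i|\}\Big)\le Ck,
\]
where $a$ and $C$ depend only on $C_1$ and $\sigma_0$.
\end{lemma}

\begin{proof}
Let $s$ be the integer with the sign of $Y_i$ whose modulus is the integer part of $\min\{|Y_i|/((2C_1+2)\sigma_i),\,\sigma_i/\sigma_0\}$. Then
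\[
\frac{sY_i}{\sigma_i}-(C_1+1)s^2\ge\frac{sY_i}{2\sigma_i}\ge a\min\{Y_i^2/\sigma_i^2,|Y_i|\}-C .
\]
Hence
\[
\exp\big(a\min\{Y_i^2/\sigma_i^2,|Y_i|\}\big)\le e^C\sum_{s\in\Z,\ |s|\le\sigma_i/\sigma_0}e^{sY_i/\sigma_i-(C_1+1)s^2}.
\]
Multiply these inequalities, expand, and apply the hypothesis to each term. The result is at most $(e^C\sum_{s\in\Z}e^{-s^2})^k$.
\end{proof}

\section{Local equilibrium}

A function is called \emph{local at $y$} if it depends only on the configuration in $B(y,2)$ and is bounded by $C(1+\omega(B(y,2)))^2$. We denote joint cumulants by $[F_1;\dots;F_k]$.

\begin{lemma}\label{lem:cum}
Let $F_i$ be local at $y_i$. Uniformly over $L$ and over the activities $z\le\bar z$,
\[
\big|[F_1;\dots;F_k]\big|\le C_k\,e^{-a_k\diam\{y_1,\dots,y_k\}} .
\]
\end{lemma}

\begin{proof}
The points can be split into two groups at distance $R\ge\diam\{y_i\}/k$. Let $F$ be a product of functions from the first group, and $G$ a product of functions from the second. All their moments are bounded, by \eqref{eq:ruelle}. Truncating them at $\pm e^{a_0R/4}$ therefore changes their covariance by $O(e^{-aR})$. Lemma \ref{lem:conc} bounds the covariance of the truncated functions by $Ce^{-a_0R/2}$. So all mixed moments factorize over the two groups up to $O(e^{-aR})$. The cumulant is a polynomial in these moments which vanishes under exact factorization.
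\end{proof}

If the activity is multiplied by $e^{s\varphi}$, then
\begin{equation}\label{eq:dcum}
\frac{\mathrm d}{\mathrm ds}[F_1;\dots;F_k]=\sum_c\big[F_1;\dots;F_k;\langle\omega,\varphi\one_c\rangle\big].
\end{equation}

\begin{lemma}\label{lem:thermo}
The functions $\varrho$ and $p$ are well defined and smooth on $(-\infty,\log z_*)$, with $p'=\varrho$ and $\varrho'>0$. Let $\lambda\le\log\bar z$ and $w$ be bounded in $C^2(\T^d)$ and $C^3(\T^d,\R^d)$ respectively. Then the Gibbs measure on $\T_L$ with activity $e^{\lambda_L}$ satisfies, uniformly in $y$,
\begin{equation}\label{eq:means}
\E\,r(y,\omega)=\varrho(\lambda_L(y))+O(L^{-2}),\qquad\E\,\cV(w)=n\int p(\lambda)\dv w+O(L^{d-2}).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:gnz}, the one-point function at $y$ is $z(y)\,\E F$ with $F=e^{-V*\omega(y)}$. For $|\zeta|\le1$, the two-point function at $y^\pm=y\pm\zeta/2$ is $z(y^+)z(y^-)e^{-V(\zeta)}\,\E F$ with $F=e^{-V*\omega(y^+)-V*\omega(y^-)}$. In both cases $F$ is bounded, local at $y$, and invariant under the reflection through $y$.

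Suppose first that $\lambda$ is constant. Condition on the configuration outside $B(y,L/4)$ and use \eqref{d:ssm}. This shows that $\E F$ is within $Ce^{-aL}$ of the expectation for the activity $e^\lambda\one_{B(y,R)}$ on $\R^d$, for every $R\ge L/4$. The limit $R\to\infty$ therefore exists. It defines $\varrho$ and $\varrho_2$, and $\varrho_2$ is radial in $\zeta$. By \eqref{eq:dcum} and Lemma \ref{lem:cum}, all derivatives of $\E F$ in $\lambda$ are bounded uniformly in $L$. Hence the limits are smooth. By interpolation, the derivatives in $\lambda$ also converge exponentially fast.

For general $\lambda$, we interpolate from the constant $\lambda_L(y)$, taking in \eqref{eq:dcum}
\[
\varphi(y')=\lambda_L(y')-\lambda_L(y)=L^{-1}\nabla\lambda(y/L)\cdot(y'-y)+O(L^{-2}|y'-y|^2).
\]
By Lemma \ref{lem:cum}, the second derivative of $\E F$ in $s\in[0,1]$ is $O(L^{-2})$. So is the first derivative at $s=0$, because the linear term does not contribute, by reflection symmetry. Also $z(y^+)z(y^-)=z(y)^2+O(L^{-2})$. The two correlation functions thus equal $\varrho(\lambda_L(y))$ and $\varrho_2(\lambda_L(y),\zeta)$ up to $O(L^{-2})$. Moreover,
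\[
L\big(w_L(y^+)-w_L(y^-)\big)=(\zeta\cdot\nabla)w(y/L)+O(L^{-2}).
\]
Inserting these expansions in \eqref{d:virial} and using radial symmetry gives \eqref{eq:means}.

Integration by parts in the positions gives $\E[\cV(w)+\langle\omega,(w\cdot\nabla\lambda)_L\rangle]=0$. By \eqref{eq:means}, it follows that $\int(p(\lambda)\dv w+\varrho(\lambda)\,w\cdot\nabla\lambda)=0$ for all $\lambda$ and $w$. This means that $p'=\varrho$.

Finally, for constant $\lambda$ we have $\E N=\Cov(N,D^*1)$ by \eqref{eq:gnz}, and $\Var(D^*1)\le Cn$ by Lemma \ref{lem:conc}. Hence $\varrho'=\lim\Var(N)/n\ge\varrho^2/C>0$.
\end{proof}

\begin{lemma}\label{lem:loceq}
For $w$ bounded in $C^3$, uniformly in $t\le T$ and in the cell $c$,
\[
\E_{\psi_t}\cR_t(w)=O(L^{d-2}),\qquad\Cov_{\psi_t}\big(\cR_t(w),\omega(c)\big)=O(L^{-1}).
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:means}. For the second, put $x=y_c/L$ and freeze the coefficients at $x$. That is, replace $\cR_t(w)$ by the translation-invariant observable
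\[
\cR^x=\big(1-P'(\rho_t(x))\big)\dv w(x)\,N-\frac12\sum_{i\ne j}\nabla V(y_i-y_j)\cdot\big((y_i-y_j)\cdot\nabla\big)w(x).
\]
Apart from an additive constant, the contribution of a cell $c'$ changes by $(1+|y_c-y_{c'}|)/L$ times a local function. By Lemma \ref{lem:cum}, the covariance changes by $O(1/L)$. By \eqref{eq:dcum} and the same lemma, replacing $\lambda_t$ by the constant $\mu=\lambda_t(x)$ changes it by another $O(1/L)$.

For the resulting homogeneous measure, translation invariance and the proof of Lemma \ref{lem:thermo} give
\[
\Cov(\cR^x,\omega(c))=\frac{|c|}n\Cov(\cR^x,N)=|c|\dv w(x)\,\big[p'(\mu)-P'(\rho_t(x))\,\varrho'(\mu)\big]+O(e^{-aL}).
\]
Here we used that $\Cov(\cR^x,N)$ is the derivative of $\E\cR^x$ in $\mu$. The bracket vanishes, because $p=P\circ\varrho$ and $\varrho(\mu)=\rho_t(x)$.
\end{proof}

\begin{lemma}\label{lem:initial}
Let $d\le3$. Under $\psi_0$, we have $\E\norm{\eta^n_0}_{-d}^2\le C$. Moreover, $\eta^n_0$ converges in law in $H^{-m}$ to the centred Gaussian field with variance $\int\chi_0h^2$.
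\end{lemma}

\begin{proof}
By \eqref{eq:means}, the mean of $\langle\eta^n_0,h\rangle$ is $O(L^{d/2-2}\norm h_\infty)$. By Lemma \ref{lem:cum}, its cumulant of order $k\ge2$ is $O(n^{1-k/2}\norm h_\infty^k)$. This gives the moment bound, and hence tightness in $H^{-m}$. For smooth $h$, freezing $h$ and $\lambda_0$ as in the previous proof shows that the variance is $\int\varrho'(\lambda_0)h^2+O(1/L)$. Since $\varrho'(\lambda_0)=\chi_0$, all cumulants converge to the Gaussian ones.
\end{proof}

\begin{lemma}\label{lem:range}
The statements in \eqref{eq:range} hold.
\end{lemma}

\begin{proof}
For a constant activity $z$ we have $\varrho=z\,\E e^{-V*\omega(0)}\le z$. The inequality $\prod_i(1-t_i)\ge1-\sum_it_i$, for $t_i\in[0,1]$, gives $\varrho\ge z(1-C_V\varrho)$. Together with $z_*\ge e/C_V$, this proves the first statement. Jensen's inequality gives $\varrho\ge z\exp(-\varrho\int V)$, so $z_*=\infty$ implies $\rho_*=\infty$.

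It remains to check \eqref{d:ssm} for $d=1$ and every $\bar z$. We may assume that $R=\dist(\Lambda,\{z\ne z'\})\ge1$. The open $R$-neighbourhood of $\Lambda$ consists of at most $1+\diam\Lambda$ intervals. Mark $\lfloor R\rfloor$ consecutive unit intervals at both ends of each of them, and take independent samples of $\psi_z$ and $\psi_{z'}$. Given the configurations outside a marked interval, it is empty in both samples with probability at least $e^{-2\bar z}$.

On the event that every end contains such an interval, exchange the two samples between the outermost ones. This is an involution of the event. It preserves the product measure and exchanges the configurations in $\Lambda$. Therefore
\[
\norm{\psi_z-\psi_{z'}}_\Lambda\le2(1+\diam\Lambda)(1-e^{-2\bar z})^{\lfloor R\rfloor}.\qedhere
\]
\end{proof}

\end{document}
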